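# The algebraic Kirchberg–Phillips question and the Cartan determinant conjecture in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic two, det(1−A) is a Morita invariant of the Leavitt path algebra of a finite graph without sinks with adjacency matrix A. In particular, L₂ and its Cuntz splice L₂₋ are not isomorphic, so the algebraic Kirchberg–Phillips question has a negative answer. Like Hüttemann, we treat these strongly graded rings as Laurent polynomial rings. We show that the "polynomial subring" is intrinsic up to a finite twist. Over any field, this reduces the problem to the Cartan determinant conjecture. We then prove that conjecture over algebraically closed fields of characteristic two.

## 1. Introduction

Let E be a finite graph without sinks, A_E its adjacency matrix, and L_k(E) its Leavitt path algebra over a field k. The *algebraic Kirchberg–Phillips question* [AALP, ALPS] asks whether the purely infinite simple algebras of this form are classified by (K₀,[1]).

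The basic test pair is L₂ and L₂₋, with adjacency matrices

$$(2)\qquad\text{and}\qquad\begin{pmatrix}2&1&0\\1&1&1\\0&1&1\end{pmatrix}.$$

Both have K₀=0, while det(1−A) is −1 and +1 respectively. The main known results are these.

- The C\*-algebras of this pair are isomorphic (Rørdam [Rø]).
- Agreement of (K₀,[1]) and of det(1−A) implies isomorphism (Abrams–Louly–Pardo–Smith [ALPS]).
- Agreement of (K₀,[1]) implies polynomial homotopy equivalence (Cortiñas–Montero [CM]).
- Over ℤ, the algebras L₂ and L₂₋ are not \*-isomorphic (Johansen–Sørensen [JS]).
- For essential matrices, *graded* Morita equivalence is strong shift equivalence (Bilich–Dor-On [BD]).

These obstructions require an involution or a grading to be preserved. Whether L₂≅L₂₋ is still listed as open in [Ra, Remark 5.5].

For a finite-dimensional algebra C, write c(C) for the determinant of its Cartan matrix. If C has finite global dimension, then c(C)=±1 (Eilenberg [Ei]). The *Cartan determinant conjecture* says that c(C)=1. Known cases include global dimension two [Z], positively graded algebras with semisimple degree-zero part [W], quasi-hereditary algebras [BF], and representation-finite algebras [En, CG]. The general case is open; see [LSZ].

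We prove the following.

**Theorem A.** Let k be any field and let E, E′ be finite graphs without sinks. Suppose L_k(E) and L_k(E′) are Morita equivalent as k-algebras. Then there are finite-dimensional algebras D, D′ of finite global dimension over the algebraic closure of k such that

$$\det(1-A_E)\,c(D)=\det(1-A_{E'})\,c(D').$$

**Theorem B.** Over an algebraically closed field of characteristic two, every finite-dimensional algebra C of finite global dimension has c(C)=1.

**Theorem C.** Let k be any field of characteristic two.

1. For finite graphs without sinks, det(1−A_E) is a Morita invariant of the k-algebra L_k(E).
2. Purely infinite simple Leavitt path algebras of finite graphs are classified, as rings, by (K₀,[1]) together with det(1−A_E).
3. The rings L₂ and L₂₋ are not Morita equivalent, and hence not isomorphic, over k or over ℤ.

*Proof from Theorems A and B.* Part 1 is immediate. A unital simple Leavitt path algebra has centre k [AC]. A Morita equivalence of such rings therefore induces an automorphism of k. This automorphism can be undone because the algebras are defined over the prime field. Parts 2 and 3 over k now follow from part 1 and [ALPS]. The statement over ℤ follows by reduction modulo 2. ∎

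I do not settle either problem in other characteristics. There, Theorem A shows that an isomorphism L₂≅L₂₋ would disprove the Cartan determinant conjecture.

**Method and credit.** Hüttemann [H] treats a strongly ℤ-graded ring as a Laurent polynomial ring exhausted by the twists of a polynomial subring. He glues two such subrings over the whole ring, and identifies the fibre terms with nilpotent twisted endomorphisms.

Our setting is loosely analogous, with polynomial subrings coming from two unrelated gradings. Section 2 shows that each lies in a finite twist of the other. Section 3 glues them and compares their categories of nilpotent modules, whose Euler forms are 1−A_E and 1−A_{E′}. It also uses the radical chain of Iyama [I].

Sections 4 and 5 prove Theorem B and are independent of Sections 2 and 3. The sign of c(C) is detected by the half turn of a torus, and it is trivial because a half turn is the square of a quarter turn. This argument draws on secondary traces [BN], Shklyarov's pairing [S], and covering homology [BCD]. It is motivated by topological field theory but does not use the cobordism hypothesis.

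## 2. The polynomial subring is intrinsic up to a twist

The algebra L=L_k(E) is generated by orthogonal vertex idempotents with sum 1, and by elements x_e∈s(e)Lr(e) and y_e∈r(e)Ls(e) for the edges e. The relations are

$$y_ex_f=\delta_{ef}\,r(e),\qquad \sum_e x_ey_e=1.$$

For a path α=e₁⋯e_m, put x_α=x_{e₁}⋯x_{e_m} and y_α=y_{e_m}⋯y_{e₁}. The elements x_αy_β span L. The x_α are linearly independent, as are the y_α [AAS]. Setting deg x_e=1 and deg y_e=−1 makes L strongly graded.

Let T=span{x_α} and R=span{y_α}. Our polynomial subring is R. It is a path algebra, hence hereditary. Let J be its ideal generated by the y_e. The twists of R are

$$F_m=\{a\in L: J^ma\subseteq R\}=\bigoplus_{|\alpha|=m}x_\alpha R .$$

They form an increasing sequence of graded R-sub-bimodules with union L. We have F_m⊆L_{≤m} and F_lF_m⊆F_{l+m}. Each F_m is a projective right R-module, so L is a flat right R-module.

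**Lemma 2.1.** If v is a vertex and 0≠a∈vR, then aL is an essential submodule of vL.

*Proof.* Let α be a shortest path occurring in a. Then ax_α is a nonzero scalar multiple of v−j for some j∈vJ. For every sufficiently long path γ starting at v, we have x_γ≡jx_γ modulo aL, and jx_γ is a combination of shorter paths starting at v. Thus vT has finite-dimensional image in vL/aL.

Let 0≠b∈vL. Since b=Σ_{|β|=N} bx_βy_β, for large N some t=bx_β is a nonzero element of vT. The space tT is infinite-dimensional because E has no sinks. It therefore meets aL nontrivially. ∎

Use primes for the objects attached to E′. A k-linear Morita equivalence gives a k-algebra

$$\begin{pmatrix}L&Q\\P&L'\end{pmatrix},\qquad QP=L,\quad PQ=L'.$$

**Proposition 2.2.** Suppose every vertex of E is the source of two distinct paths of equal length. Then for all p∈P and q∈Q there is an m with qR′p⊆F_m.

*Proof.* Fix a vertex v of E′, and write 1_L=Σq_ip_i. Define

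$$W=\{w\in vP:\ wuq_i\in R'\text{ for all }i\text{ and all vertices }u\text{ of }E\}.$$

Then Wu⊆W for every vertex u of E, and W⊆Σ_i vR′p_i. For each p∈P we have vJ′^Np⊆W when N is large. Hence

$$vR'p\subseteq W+(\text{a finite-dimensional space}).\tag{1}$$

Embed the right L-module P as a direct summand of L^d, and grade L^d coordinatewise. Applying (1) to the elements p_ix_e, we find m such that

$$Wx_e\subseteq W+F_m^d\quad\text{for every edge }e.\tag{2}$$

*Step 1: every nonzero w∈W generates an essential submodule of vP.* Some wq_i is a nonzero element of vR′. By Lemma 2.1, wQ is essential in vL′. The claim follows because N↦NQ is an isomorphism from the submodule lattice of vP to that of vL′.

*Step 2: W⊆L^d_{≤m}.* Suppose w∈W has top homogeneous component w_δ of degree δ>m. Repeated use of (2) shows that whenever w_δx_β≠0, it is the top component of an element of Wr(β).

Choose β such that t=w_δx_β is a nonzero element of T^d, and put u=r(β). A nonzero coordinate of t is a combination of paths of equal length ending at u. Multiplying it on the left by a suitable y_α gives a nonzero scalar multiple of u. So a↦ta is injective on uL.

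Take distinct paths γ₁, γ₂ of equal length starting at u. Choose w_i∈Wr(γ_i) with top component tx_{γ_i}. Every nonzero element of w_iL then has its top component in tx_{γ_i}L. Since tx_{γ₁}L∩tx_{γ₂}L=0, we get w₁L∩w₂L=0. This contradicts Step 1.

*Step 3: W⊆F_m^d.* Put Y=span{y_e}. From w=Σ_e wx_ey_e and (2), we get W⊆WY+F_m^d. Iterating and using Step 2 gives

$$W\subseteq L^d_{\le m-N}+F_m^d\quad\text{for all }N.$$

Since F_m^d is graded, the claim follows.

By (1), vR′p lies in some F_{m′}^d. The map P→L given by q extends to L^d, where it is multiplication by a row with entries in some F_l. Thus qvR′p⊆F_{l+m′}. Now sum over v. ∎

## 3. Gluing the two subrings: proof of Theorem A

We may assume k algebraically closed. Since K₀(L)=coker(1−A_E^t), one determinant vanishes exactly when the other does. In that case take D=D′=k.

Otherwise, both graphs satisfy the hypothesis of Proposition 2.2. Indeed, a vertex emitting only one path of each length leads to a cycle without exit, which makes 1 an eigenvalue of the adjacency matrix.

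In this section, modules are left modules unless stated otherwise, and their homomorphisms act on the right.

**Lemma 3.1.** There are an R–R′-sub-bimodule B⊆Q and an R′–R-sub-bimodule B′⊆P such that:

1. B and B′ are finitely generated projective as left modules.
2. The products I=BB′ and I′=B′B satisfy J^m⊆I⊆J and J′^m⊆I′⊆J′ for some m.
3. The multiplication maps P⊗_R B→L′ and Q⊗_{R′}B′→L are injective.

*Proof.* This time write 1_{L′}=Σ_{i=1}^n p_iq_i. Define

$$B=\{q\in Q: qR'p_i\subseteq R\text{ for all }i\}.$$

This is a sub-bimodule. By Proposition 2.2, every element of Q/B is killed by a power of J.

Since q=Σ(qp_i)q_i, the map q↦(qp_i)_i embeds B in R^n, so B is projective. The same formula gives B⊆U:=ΣRq_i. As J^mU⊆B for large m, the module B is finitely generated.

The right R-module P is flat, so P⊗_R B→P^n is injective. This map factors through L′, which proves (3). Construct B′ symmetrically.

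Now BB′ is a finitely generated left R-submodule of L, so J^jBB′⊆J for large j. Replace B by J^jB, and shrink B′ in the same way. This preserves the properties already established and gives the upper bounds in (2).

Every element of P/B′ is killed by a power of J′, so L′B′=P and hence QB′=L. Write 1=Σa_jb′_j with a_j∈Q and b′_j∈B′. For large m all J^ma_j lie in B, so J^m⊆I. The other lower bound is symmetric. ∎

**Lemma 3.2.** Let f be an idempotent in a ring Γ. Suppose fΓf has finite left global dimension and the Γ-modules killed by f have bounded projective dimension. Then Γ has finite left global dimension.

*Proof.* For a module Y, induce a bounded projective resolution of fY up to Γ. The resulting complex of projectives maps to Y. The homology of the cone is killed by f and lies in a range independent of Y. Hence Ext^i(Y,−) vanishes beyond a uniform bound. ∎

### The glued ring

Put

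$$\Lambda=\begin{pmatrix}R&B\\B'&R'\end{pmatrix},$$

with diagonal idempotents ε and ε′. For a left ideal U with I⊆U⊆R, let M(U) be the submodule of Λε with components U and B′.

Let N be a finite direct sum of modules M(U) and copies of Λε′, and let f∈{ε,ε′}. Then:

(∗) *The module fN is finitely generated projective over fΛf, and Λf⊗_{fΛf}fN→N is injective with finite-dimensional cokernel.*

Projectivity follows from Lemma 3.1(1) and heredity of R. Injectivity follows from Lemma 3.1(3) and the injections B′⊗_RU→P⊗_RU→P. The nonzero cokernels are sums of modules U/I, R′/I′ and B′/B′U. The last is a quotient of B′/B′I=B′/I′B′, so all are finite-dimensional.

By (∗), ΛfN belongs to add(Λf). Thus a map into N factors through add(Λf) exactly when its image lies in ΛfN.

Form the quotient category of these modules by the maps factoring through add(Λε′). The functor N↦N/Λε′N is faithful on this quotient, so its Hom spaces are finite-dimensional.

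Set M₀=Λε. Define M_{i+1}⊆M_i to be the sum of Λε′M_i and the images of those endomorphisms of M_i that lie in the radical of its endomorphism algebra in the quotient category. Each M_i has the form M(U). By Nakayama's lemma, the chain reaches M_t=M(I), which is zero in the quotient category. Define

$$M=\Lambda\varepsilon'\oplus M_0\oplus\dots\oplus M_{t-1},\qquad \Gamma=\operatorname{End}_\Lambda(M).$$

Write ε, ε′∈Γ also for the projections onto M₀ and Λε′. Put

$$D=\Gamma/\Gamma\varepsilon'\Gamma,\qquad D'=\Gamma/\Gamma\varepsilon\Gamma.$$

We have εΓε=R, ε′Γε′=R′ and εΓε′Γε=I. For f∈{ε,ε′}, statement (∗) gives three facts:

- fΓ=fM is finitely generated projective over fΓf.
- ΓfΓ=Hom_Λ(M,ΛfM) is a finitely generated projective left Γ-module.
- Γ/ΓfΓ acts faithfully on M/ΛfM, so it is finite-dimensional.

Since ΓfΓ is idempotent and projective, Tor_i^Γ(Γ/ΓfΓ,Γ/ΓfΓ)=0 for i>0. Consequently, Ext groups of Γ/ΓfΓ-modules may be computed over Γ.

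**Lemma 3.3.** The algebras D and D′ have finite global dimension.

*Proof.* In the quotient category put N_i=⊕_{l≥i}M_l and D_i=End(N_i). Then D₀=D and D_t=0.

For l≥i, the space M_l/Λε′M_l is spanned by the images of maps from M_i. Hence every radical map M_l→M_i has image in M_{i+1}. It follows that the injection of projective D_i-modules

$$\operatorname{Hom}(N_i,M_{i+1})\longrightarrow\operatorname{Hom}(N_i,M_i)$$

has semisimple cokernel.

Every simple D_i-module killed by the projection onto N_{i+1} is a quotient of this cokernel, and hence a summand. It therefore has projective dimension at most one. Lemma 3.2 and descending induction show that D has finite global dimension.

Now D has projective dimension at most one over Γ, and R′ is hereditary. So Γ has finite left global dimension by Lemma 3.2. The comparison of Ext groups gives the same conclusion for D′. ∎

### Comparing Euler forms

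Let 𝒩 be the category of finite-dimensional Γ-modules each of whose composition factors is a D-module or a D′-module. Its objects have finite resolutions by finitely generated projective Γ-modules. So the Euler form

$$\chi(Y,Z)=\sum_i(-1)^i\dim\operatorname{Ext}^i_\Gamma(Y,Z)$$

is defined on the finitely generated free abelian group K₀(𝒩).

For a vertex v of E, put S_v=Rv/Jv and ∇_v=Hom_R(εΓ,S_v). The module ∇_v is finite-dimensional and ε∇_v=S_v. Thus exactly one of its composition factors, say Y_v, is not a D′-module.

We have ε′Y_v=0. Otherwise simplicity would give εY_v=IεY_v, which is zero because I⊆J. Hence ∇_v∈𝒩.

Conversely, let Y∈𝒩 be simple with εY≠0. Then εY is a simple R/I-module, so it is some S_v. A simple module not killed by ε is determined by εY, so Y≅Y_v.

The simple D′-modules and the ∇_v therefore form a basis of K₀(𝒩). Adjunction gives

$$\operatorname{Ext}^*_\Gamma(Y,\nabla_v)=\operatorname{Ext}^*_R(\varepsilon Y,S_v).$$

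This vanishes for D′-modules Y. The resolution

$$0\to\bigoplus_{s(e)=u}Rr(e)\to Ru\to S_u\to0$$

gives χ(∇_u,∇_v)=(1−A_E)_{uv}. So the matrix of χ is block triangular, and

$$\det\chi=\det(1-A_E)/c(D').$$

The symmetric calculation gives det χ=det(1−A_{E′})/c(D). The determinant of an integral bilinear form does not depend on the basis, so Theorem A follows. ∎

## 4. Coefficients that detect a sign in characteristic two

From now on, k is algebraically closed of characteristic two. We work in ∞-categories, and tensor products are derived. We use three published results.

**(BH)** [BH, §9]. There is a functor 𝒢↦SH(𝒢) on finite groupoids, where SH(BG) is the category of genuine G-spectra. A map p induces a symmetric monoidal functor p_⊗ preserving sifted colimits. For an injection of groups it is the norm, and for a surjection it is geometric fixed points. The symmetric monoidal functors from spans of finite 𝒢-sets to SH(𝒢) carry coinduction to p_⊗.

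**(HM)** [HM]. We have π₀THH(k)=k, π₁THH(k)=0 and π₁(THH(k)^{C₂})=0.

**(NS)** [NS, Theorem IV.1.15]. The Tate-valued Frobenius 𝔽₂→𝔽₂^{tC₂}≃∏_iΣ^i𝔽₂ has component Sq^i in each degree i≥0.

For a connected finite groupoid 𝒢, regard each object as a map x:∗→𝒢. Define

$$X_{\mathcal G}=\operatorname*{colim}_{x\in\mathcal G}x_\otimes k,\qquad \mathcal V(\mathcal G)=\operatorname{Mod}_{X_{\mathcal G}}\mathrm{SH}(\mathcal G),\qquad \Theta(\mathcal G)=\operatorname{End}_{\mathcal V(\mathcal G)}(\mathbf 1).$$

The colimit is taken in commutative algebras, and Θ(𝒢) is a ring spectrum.

The functors p_⊗ preserve colimits of commutative algebras, so there are natural maps p_⊗X_𝒢→X_{𝒢′}. Applying p_⊗ and extending scalars makes 𝒱 a functor, with 𝒱(∗)=Mod_k. Its transition functors need not be additive. They are symmetric monoidal and preserve geometric realizations, so they preserve relative tensor products.

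Let η∈π₁Θ(𝒢) be the image of the Hopf element of the sphere spectrum.

**Lemma 4.1.**

1. π₁Θ(BC₂)=0.
2. For G=C₂×C₂, there is an additive map κ:π₁Θ(BG)→k that is invariant under self-equivalences of BG and satisfies κ(η)≠0.

*Proof.* For a connected space Z, let Y(Z)=k^{⊗Z}, formed in commutative ring spectra. Thus Y(S¹)=THH(k). We claim that π₀Y(Z)=k, that π₁Y(Z)=0, and that π₂Y(Z) is generated by the images of π₂Y(S¹) under loops in Z.

For a wedge of circles this follows from (HM), since Y(Z) is then a tensor product over k of copies of THH(k). The formula Y(S^{j+1})=k⊗_{Y(S^j)}k shows inductively that Y(S^j)→k has 2-connective fibre for j≥1. Attaching a cell of dimension at least two is base change along such a map. It is therefore bijective on π₀ and π₁ and surjective on π₂. This proves the claim.

The geometric fixed points of X_𝒢 are Y(𝒢). This gives a ring map Θ(𝒢)→Y(𝒢), natural for surjections of groups. The underlying spectrum of X_{BC₂} is Y(EC₂)=k. Isotropy separation therefore gives a fibre sequence

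$$k_{hC_2}\longrightarrow\Theta(BC_2)\longrightarrow Y(BC_2),\tag{3}$$

with boundary map ∂:π₂Y(BC₂)→π₁(k_{hC₂})=k.

(1) Taking the colimit that defines X_{BC₂} only over the nontrivial loop S¹→BC₂ gives the genuine C₂-spectrum THH(k). Its isotropy separation sequence maps to (3). By (HM), its boundary map onto π₁(THH(k)_{hC₂})=k is surjective. Hence ∂ is surjective, which proves (1).

(2) Let K range over the three subgroups of G of order two. The spectrum Θ(BG) maps naturally to

$$\Theta'=Y(BG)\times_{\prod_KY(B(G/K))}\prod_K\Theta(B(G/K)).$$

By (3),

$$\pi_1\Theta'=\operatorname{coker}\big(\pi_2Y(BG)\to k^3\big).$$

A nontrivial loop in BG remains nontrivial in exactly two of the three quotients. A class in π₂Y(BG) coming from that loop therefore maps to a permutation of (a,a,0). So the sum of the coordinates is well defined on π₁Θ′. This defines κ. Self-equivalences of BG only permute the coordinates, so κ is invariant.

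The unit of Θ′ factors through its pullback along k=Y(∗)→Y(BG). This pullback is the fibre product over k of three copies of

$$k\times_{k^{tC_2}}k^{hC_2},$$

where k→k^{tC₂} is the Tate-valued Frobenius. Each copy has π₁=k. Thus η is represented by (a,a,a), where a is the class of η in one copy, and κ(η)=a.

The element a comes from the same construction over 𝔽₂. There, by (NS), the spectrum maps to the fibre of Sq²:𝔽₂→Σ²𝔽₂. If a were zero, the unit would extend over the cone of η. Then Sq² would vanish on the bottom cohomology class of that cone, contradicting the fact that Sq² detects η. ∎

## 5. Proof of Theorem B

We may assume C basic, with primitive orthogonal idempotents e₁,…,e_n. Replacing C by C×k×k, we may assume n≥3. Put

$$\mathbf c=(\dim e_iCe_j)\in GL_n(\mathbb Z).$$

By Keller [K, Proposition 2.5], the inclusion kⁿ⊆C induces an isomorphism on Hochschild homology.

### 5.1. Local algebra

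Write tensor products of bimodules over C by juxtaposition, and put tr(X)=C⊗_{C^e}X.

Since C has finite global dimension, the Serre bimodule S=Hom_k(C,k) is invertible and S⁻¹ is a perfect bimodule. Fix equivalences

$$\nu:C\to SS^{-1},\qquad \mu:S^{-1}S\to C$$

satisfying the triangle identities.

We write X_{ij} for a bimodule whose left action is numbered i and whose right action is numbered j, and we call these actions *legs*. Define

$$\psi:C_{12}\otimes C_{34}\longrightarrow \operatorname{Hom}_k(C_{23},C_{14})=S_{32}\otimes C_{14},\qquad a\otimes b\mapsto(x\mapsto axb).$$

Let ψ^♭ be obtained by exchanging 1↔3 and 2↔4. We need three properties.

**Symmetry.** Tensor ψ with S on leg 4, and tensor ψ^♭ with S on leg 3. The modules are free on the legs concerned, so these are ordinary tensor products. Both results are the map

$$C_{12}\otimes S_{34}\to S_{32}\otimes S_{14},\qquad a\otimes\xi\mapsto\big((x,y)\mapsto\xi(yax)\big).$$

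Tensoring with S⁻¹ on both legs gives an equivalence of arrows

$$S^{-1}\otimes_3\psi\ \simeq\ \psi^\flat\otimes_4S^{-1}.\tag{4}$$

It is the identity on the factors 12 and 34, it is μ on the factor 32, and it is ν on the factor 14.

**Cap.** Evaluation at 1 gives tr(S)→k. Define cap:tr(SS⁻¹S)→k by first cancelling either adjacent pair. The two choices agree by the triangle identity.

Joining legs 2 and 3 of ψ, and then evaluating at 1, gives

$$C\longrightarrow\operatorname{tr}(S)\otimes C\longrightarrow C.\tag{5}$$

This bimodule map sends 1 to 1, so it is the identity.

**Cup.** Joining legs 2 and 1 of ψ through a bimodule X gives tr(X)⊗C→SX. Its adjoint is a map

$$\operatorname{tr}(X)\to\operatorname{RHom}_{C^e}(C,SX).$$

For X=C⊗_kC, this is the isomorphism from C to its endomorphisms as a right module. Hence it is an equivalence for every perfect X. Taking X=S⁻¹, choose cup:k→tr(S⁻¹) such that

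$$C\xrightarrow{\ \mathrm{cup}\otimes1\ }\operatorname{tr}(S^{-1})\otimes C\longrightarrow SS^{-1}\quad\text{is }\nu.\tag{6}$$

### 5.2. A diagram on the torus

Let Σ=ℝ²/ℤ², and let ρ be the rotation through 90° about the origin. The boundary of the square |x|+|y|≤½ divides Σ into that square, coloured black, and a second square, coloured white. They share two vertices and four edges. Orient the edges counterclockwise around the black square and number them 1, 2, 3, 4. Then ρ sends edge i to edge i+1.

Replace the two vertices by small discs Δ₁ and Δ₂, truncating the squares and edges. The boundary of each disc consists of four *corner arcs*. Write ij for the corner arc from the end of edge i to the start of edge j.

| Disc | Black corners | White corners |
|---|---|---|
| Δ₁ | 12, 34 | 14, 32 |
| Δ₂ | 23, 41 | 21, 43 |

For a connected subcomplex O⊆Σ, let 𝒢_O be the groupoid of paths in O, where two paths with the same endpoints are identified if their difference vanishes in H₁(Σ;𝔽₂). Put 𝒱_O=𝒱(𝒢_O). This is functorial for inclusions and rotations. We have 𝒢_Σ≃B(C₂×C₂), and we put Θ=Θ(𝒢_Σ).

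If O is contractible, the map 𝒢_O→∗ identifies 𝒱_O with Mod_k, compatibly with inclusions and rotations. We can therefore *place* k-linear data on a contractible subcomplex and transport them to any larger subcomplex.

For j∈ℤ/4, define a labelling ℓ_j as follows.

- Place the algebra C at each endpoint of an arc.
- Place S⁻¹ on edge j, and S on the two white corners adjacent to it. Place the bimodule C on all other edges and corners.
- On each Δ_i place ψ, with its legs renumbered, as a map from the product of the black corners to the product of the white corners.
- Place cup on the black square and cap on the white square.

Contract the two maps ψ with the four edge bimodules. The contraction is a functor of two variables, so it gives a commutative square in 𝒱_Σ. Adding cup and cap gives

$$\begin{array}{ccccccc}
\mathbf 1&\xrightarrow{\mathrm{cup}}&Q_{00}&\xrightarrow{\Delta_1}&Q_{10}&&\\
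&&\downarrow{\scriptstyle\Delta_2}&&\downarrow{\scriptstyle\Delta_2}&&\\
&&Q_{01}&\xrightarrow{\Delta_1}&Q_{11}&\xrightarrow{\mathrm{cap}}&\mathbf 1.
\end{array}\tag{7}$$

Here Q₀₀ and Q₁₁ are the cyclic tensor products around the black and white squares. The composite is a point z_j∈Ω^∞Θ. By construction, ρ carries the diagram for ℓ_j to the diagram for ℓ_{j+1}, exchanging the two routes through the square. Thus ρz_j=z_{j+1}.

### 5.3. The quarter turn

Place the equivalence (4) on the contractible union of Δ₁ with edges 3 and 4. Contracting it with the remaining labels, which are unchanged, gives an equivalence from the whole commutative square for ℓ₃ to that for ℓ₄.

On the black circle, this is the identity of tr(S⁻¹). On the white circle, after the cancellations defining the caps, it is induced by

$$S\xrightarrow{\nu1}SS^{-1}S\xrightarrow{1\mu}S,$$

which is the identity. So the equivalence respects cup and cap. Choose the two required homotopies in Mod_k and place them on the two squares.

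We obtain an equivalence σ between the diagrams (7) for ℓ₃ and ℓ₄, and hence a path λ from z₃ to ρz₃. The composite ρ(σ)∘σ gives the path

$$\tau_C=\lambda\cdot\rho(\lambda):\ z_3\rightsquigarrow\rho^2z_3.\tag{8}$$

Both σ and ρ(σ) are equivalences of entire diagrams. We may therefore compute τ_C using only the route through Q₁₀.

### 5.4. The half turn

Let O be the circle formed by edges 4, 1 and corners 41, 14. Let O′ be the circle formed by edges 2, 3 and corners 23, 32. They cut Σ into two annuli:

$$O_b=\text{black square}\cup\Delta_1,\qquad O_w=\text{white square}\cup\Delta_2.$$

The groupoids of all four sets are equivalent to BC₂. The half turn ρ² exchanges O and O′ and preserves each annulus.

Let 𝒟 be the space of quadruples

$$V\in\mathcal V_O,\quad V'\in\mathcal V_{O'},\quad u:\mathbf 1\to V\otimes V'\ \text{ in }\mathcal V_{O_b},\quad w:V\otimes V'\to\mathbf 1\ \text{ in }\mathcal V_{O_w}.$$

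Transporting to 𝒱_Σ and composing gives a ρ²-equivariant map Z:𝒟→Ω^∞Θ.

The route through Q₁₀ for ℓ₃ defines a point d_C∈𝒟 with Z(d_C)=z₃. Here V and V′ are the cyclic tensor products along O and O′. Along this route, σ and ρ(σ) are formed separately on the two circles and the two annuli. Hence τ_C is the image of a path

$$\widetilde\tau_C:d_C\rightsquigarrow\rho^2d_C\quad\text{in }\mathcal D.$$

**Lemma 5.1.** There are equivalences V≃1ⁿ and V′≃1ⁿ under which:

1. the component V′→ρ²V of $\widetilde\tau_C$ is the identity matrix;
2. w has matrix **c**, up to transposition;
3. u is the copairing inverse to w.

*Proof.* The circle O is labelled only by C. The same is true of O′ after cancelling S⁻¹S by μ.

For a circle so labelled, let C̃ be the algebra at a base point, viewed in 𝒱(BC₂), and let g be its monodromy. The cyclic tensor product is the g-twisted Hochschild object of C̃. The linear maps e_i:k→C give classes

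$$[e_i]:\mathbf 1\to\widetilde C\to V.$$

These classes form a basis. We check this on underlying spectra and on geometric fixed points.

- The underlying spectrum of V is the Hochschild complex of C⊗_kC twisted by the flip. This is the Hochschild complex of C, and [e_i] corresponds to the class of e_i. Keller's theorem applies.
- The geometric fixed points of V form a connective Y(BC₂)-module. An equivalence of connective modules can be detected after base change to π₀Y(BC₂)=k. This base change is again the Hochschild complex of C, with the same classes.

These bases are preserved by changing the base point, deforming a circle labelled by C, or rotating it. Indeed, those identifications are natural in the algebra and are trivial for the algebra k. The classes come from kⁿ, where they are determined by their images under the projections kⁿ→k.

(1) On O′, the equivalence σ is the cancellation μ and ρ(σ) is the identity. So the bases correspond.

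(2) The map w is ψ on Δ₂ followed by cap. The map ψ sends e_i⊗e_j to the projection x↦e_ixe_j of C. Closing the white circle and applying cap gives the trace of the norm of this projection composed with g.

Choose a basis of C adapted to the decomposition C=⊕e_iCe_j, and let β_{ij} be its part in e_iCe_j. By (BH), the trace can be computed in spans of finite C₂-sets. It is the fixed set of the flip on β_{ij}×β_{ij}, namely β_{ij} with trivial action. So the matrix entry is the integer dim e_iCe_j.

(3) Cut Σ open along O. The same constructions apply to the resulting cylinder, whose groupoid is BC₂. The composite

$$(1\otimes w)(u\otimes1):V\to V$$

consists of four operations: cup, Δ₁, Δ₂ and cap. The middle two act on different tensor factors, so we may exchange them.

In the cylinder, the black square and Δ₂ meet only along corner 23, so their union is contractible. We can therefore compute cup followed by Δ₂ in Mod_k. By (6), it moves the circle across this union and inserts the pair SS⁻¹ by ν, on corner 43 and edge 3.

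Likewise, the white square and Δ₁ meet only along corner 32. By (5), Δ₁ followed by cap removes the same pair by ν⁻¹ and moves the circle across the rest of the cylinder.

The composite is thus a deformation of a circle labelled by C. It preserves the basis, which proves (3). ∎

### 5.5. Conclusion

For a finite set F, let d(F)∈𝒟 have V=V′=1^F, with u and w given by the diagonal spans. Put d₀=d({1,…,n}).

We compute Z(d(F)) using (BH). Let Σ̃→Σ be the cover with group H₁(Σ;𝔽₂), and use tildes for preimages. Transport from O to Σ sends F to Map(π₀Õ,F), and similarly for O′, O_b and O_w. The composite span is therefore

$$\operatorname{Map}(\pi_0\widetilde O_b,F)\times_{\operatorname{Map}(\pi_0\widetilde O\sqcup\pi_0\widetilde O',F)}\operatorname{Map}(\pi_0\widetilde O_w,F)=\operatorname{Map}(\pi_0\widetilde\Sigma,F)=F,$$

with trivial action and naturally in F. So F↦Z(d(F)) is the standard map from finite sets to the sphere spectrum, followed by the unit of Θ. In particular, Z(d₀)=n, and **a transposition of F maps to η**.

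By Lemma 4.1(1), the mapping spaces containing u and w have trivial fundamental groups. An automorphism of d₀ is therefore determined up to homotopy by its two matrices. Sending a to the pair (a,(a^t)⁻¹) defines a homomorphism GL_n(ℤ)→π₁(𝒟,d₀). Composing with Z and κ gives

$$\theta:GL_n(\mathbb Z)\longrightarrow(k,+).$$

Since n≥3, the group SL_n(ℤ) is perfect, so θ factors through the determinant. Its value on a transposition is κ(η)≠0. Hence

$$\theta(a)=0\iff\det a=1.\tag{9}$$

Next, let z∈Ω^∞Θ lie in the component of n, and let τ be a path from z to ρ²z. Choose a path γ from n to z. The point n comes from the sphere spectrum, so it is canonically fixed by ρ. Define

$$\kappa(\tau)=\kappa\big(\gamma\cdot\tau\cdot\rho^2(\gamma)^{-1}\big).$$

This is independent of γ because κ is ρ-invariant.

By Lemma 5.1(2) and (3), changing the basis of V′ to the dual basis identifies d_C with d₀. By Lemma 5.1(1), the paths $\widetilde\tau_C$ and $\widetilde\tau_{k^n}$ then differ by the automorphism attached to a matrix a obtained from **c** by possibly inverting and transposing. Here the component V′→ρ²V determines the other component, and the homotopies are unique. Consequently,

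$$\kappa(\tau_C)=\kappa(\tau_{k^n})+\theta(a),\qquad \det a=\det\mathbf c.\tag{10}$$

Finally, by (8), the loop defining κ(τ_C) is v+ρv, where v=γ·λ·ρ(γ)⁻¹. Thus

$$\kappa(\tau_C)=2\kappa(v)=0.$$

The same argument applies to kⁿ. Equation (10) gives θ(a)=0, and (9) gives det **c**=1. This proves Theorem B, and with it Theorem C. ∎
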